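# Closed rays in the Lorentz mirror model on the triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Lorentz mirror model on the triangular lattice, each site is empty with probability $1-p$ and otherwise carries one of two mirrors, with equal probabilities. For $p=1$ the light rays are the interfaces of critical site percolation. For $p<1$ they cross each other, and simulations of Cohen and Wang (1995) indicate that they are nevertheless all closed, with a polynomial tail. We prove this for every $p$ close enough to $1$. The proof removes the crossings scale by scale. Its main step is a derivation of box-crossing and six-arm estimates with absolute constants for dependent planar colourings, without the FKG inequality.

## 1. The model and the main result

### 1.1. Mirrors on the square lattice

Place a diagonal mirror at each site of $\mathbb Z^2$ with probability $p$, the two diagonals being equally likely, and send light along the edges. This is the mirror model of Ruijgrok and Cohen; see [Gri99, §13.3]. For $p=1$ the rays are interfaces of critical bond percolation, so they are all closed. The same conclusion is conjectured for every $p>0$; see [EGH25, Rya26] for recent accounts. Rays cross at empty sites, and this destroys both the link with percolation and monotonicity.

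Kozma and Sidoravicius [KoS13] proved that a ray reaches distance $n$ with probability at least $1/(2n+1)$. Hence closure cannot be proved by confining rays in subcritical clusters, as one does for the Manhattan pinball at high density [Li21]. We study the triangular version of the problem, which has the same two difficulties.

### 1.2. Mirrors on the triangular lattice

**A. The model.** Let $\mathbb T$ be the triangular lattice with unit edges, one of the edge directions being vertical. Independently at each site, we pair the six half-edges as follows.

- With probability $1-p$ the site is **empty**: opposite half-edges are paired.
- With probability $p$ it carries a **mirror**: the half-edges are grouped into three pairs of neighbours, in one of the two possible ways, chosen uniformly.

The pairings split the edges into **rays**, each of which is closed or bi-infinite. We write $\mathbb P_p$ for the law of the configuration. This model was introduced by Kong and Cohen [KC91]. It is equivalent to the model of left and right rotators by $2\pi/3$, each of density $p/2$ [CW95, §5].

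**B. Earlier work.** Bunimovich and Troubetzkoy [BT92] proved that all rays are closed when there is no empty site, and also in asymmetric versions where one type of mirror percolates. Cohen and Wang [CW95] found numerically that the symmetric model is critical for $p<1$ as well: all rays close, but only polynomially fast. They asked for an explanation, and for a percolation structure behind the long rays [CW95, §6, Questions 2 and 4]. Further simulations are in [CC96]. To our knowledge, closure had not been proved for any $p<1$.

**C. Chords.** Let $B(x,R)$ be the open disc and let $A(x;r,R)=\{z:r<|z-x|<R\}$.

**Definition 1.1.** A **chord** of $B(x,R)$ is a maximal piece of a ray inside this disc, other than a whole closed ray. We write $N(x;r,R)$ for the number of chords that come within distance $r$ of $x$, and
$$\pi_i(r,R)=\pi_i^p(r,R)=\sup_x\mathbb P_p[N(x;r,R)\ge i].$$

### 1.3. The main result

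**Theorem 1.2.** *There exist $p_0<1$, $a>0$ and $C<\infty$ such that the following holds for every $p\in[p_0,1]$.*

*i) The diameter $\Delta$ of the ray through a given edge satisfies*
$$\frac1{Cn}\le\mathbb P_p[\Delta>n]\le Cn^{-a},\qquad n\ge1.$$
*In particular, almost surely all rays are closed, but their mean length is infinite.*

*ii) For all $1\le r<R$, we have $\pi_1(r,R)\le C(r/R)^a$ and $\pi_3(r,R)\le C(r/R)^{2+a}$.*

The lower bound in i) holds for every $p\in[0,1]$. The upper bounds are perturbative, and $p_0$ is not explicit. We do not treat small $p$, unequal mirror densities or the square lattice, and we do not identify the exponents.

## 2. Strategy and organization of the paper

### 2.1. Some notations

We write $E^s$ for the closed $s$-neighbourhood of a set $E$. The letters $c,C$ denote positive absolute constants that may change from line to line.

**Orientation.** Orient the edges of $\mathbb T$ along three directions at angles $2\pi/3$ from each other. All three pairings join incoming half-edges to outgoing ones, so rays are oriented. A face is black if it lies to the right of its edges, and white otherwise.

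Around each site $v$, draw the hexagon $H_v$ whose vertices lie on the six edges at distance $1/4$ from $v$. Inside $H_v$, draw the pairing by straight segments. A mirror uses three alternate sides of $H_v$. These cut $H_v$ off from the three adjacent faces of one colour, and we give $H_v$ the other colour.

**Colourings.** A **colouring** is a covering of the plane by a closed black set and a closed white set whose intersection is the boundary of each, and is a locally finite disjoint union of simple polygonal curves, called **interfaces**. A configuration without empty sites defines a colouring whose interfaces are its rays. Chords and the numbers $N$ are defined for colourings by means of interfaces.

A black path is a path in the black set. It may follow an interface, but it cannot pass to the white side. Each chord splits its disc into two parts, called its black side and its white side.

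**Two properties of $N$.** First, $2N(x;r,R)$ is the number of arcs that cross $A(x;r,R)$ from one circle to the other. So $N$ depends only on the sites within distance $1$ of this annulus. Second, $N$ does not decrease when the inner disc is enlarged or the outer disc is shrunk.

### 2.2. Two intermediate results

Let $(\sigma_j)$ be the colourings defined by random configurations without empty sites, on copies of $\mathbb T$ whose mesh tends to $0$. Set
$$\bar\pi_i(r,R)=\limsup_{j\to\infty}\ \sup_x\mathbb P[N_{\sigma_j}(x;r,R)\ge i].$$

**Definition 2.1.** The sequence is **admissible** if it satisfies the following conditions.

- **(A1)** There are independent variables attached to the sites, and numbers $\ell_j\to0$ larger than the mesh, such that $\sigma_j$ near any point is a function of the variables within distance $\ell_j$ of that point.
- **(A2)** The law of each configuration is invariant under the isometries of its lattice.
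- **(A3)** For each $R>0$, we have $\bar\pi_1(r,R)\to0$ as $r\to0$.
- **(A4)** For each $R>0$, we have $r^{-2}\bar\pi_3(r,R)\to0$ as $r\to0$.

Translations and rotations by $2\pi/3$ preserve the colours, while reflections in lattice lines exchange them. A dilation of an admissible sequence by a fixed factor is admissible.

**Proposition 2.2 (Self-improvement).** *There are absolute constants $c,C$ such that every admissible sequence satisfies*
$$\bar\pi_1(r,R)\le C(r/R)^c,\qquad\bar\pi_3(r,R)\le C(r/R)^{2+c}\qquad(0<r<R).$$

The constants do not depend on the rates in (A3) and (A4). This is what allows an induction on scales to close.

**Proposition 2.3 (Removal of empty sites).** *Let $a>0$ and $M\ge1$. There exists $\varepsilon_1>0$ with the following property. Let $p_j\ge1-\varepsilon_1$ and $n_j\to\infty$, and assume that at parameter $p_j$,*
$$\pi_1(r,R)\le M(r/R)^a,\qquad\pi_3(r,R)\le M(r/R)^{2+a}\tag{2.1}$$
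*for all $1\le r<R\le n_j$. Then there is an admissible sequence such that, whenever $0<4r<R$ and $i\in\{1,3\}$,*
$$\limsup_j\pi_i^{p_j}(rn_j,Rn_j)\le\bar\pi_i(2r,R/2).$$

### 2.3. Some ideas of proof

If at most two long pieces of ray visit a cluster of empty sites, then, thanks to the orientation, mirrors can imitate this cluster exactly. So a crossing survives to the next scale only at a place with three chords, that is, six arms. Such places are rare if the six-arm exponent exceeds $2$. This makes the model almost planar at the next scale, and Proposition 2.2 then restores the six-arm estimate at that scale.

Several ingredients have antecedents.

- Judging the relevance of crossings by a multi-arm exponent is a standard heuristic in physics [JRS03, NSSO13].
- The hierarchical removal of islands of defects goes back to Gács [Gác86]; see also [DRS12]. We decouple a defect from an arm event by passing to an event determined by a smaller annulus, as is done for Voronoi percolation in [Van18].
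- Beffara and Gayet [BG17] proved box-crossing estimates for Gibbs measures close to product measures, replacing FKG by explorations and an induction on scales. Section 6 is in the same spirit, and uses Smirnov's reflection argument (see [Wer09]).
- The use of six-arm bounds to turn near contacts into contacts appears in [CN06]. The exclusion of six-arm points by crossing estimates appears in [KeS17].

Section 3 deduces Theorem 1.2 from the two propositions, and Section 4 proves Proposition 2.3. Sections 5 to 7 prove Proposition 2.2 and do not depend on Sections 3 and 4.

## 3. Proof of the main result

### 3.1. The upper bounds

We use one external result. In critical site percolation on $\mathbb T$, for $1\le r<R$, the annulus $A(x;r,R)$ is crossed by one arm with probability at most $C(r/R)^c$, and by six arms of alternating colours with probability at most $C(r/R)^{2+c}$. This follows from Russo–Seymour–Welsh theory, the value $2$ of the five-arm exponent and Reimer's inequality; see [KSZ98, Nol08]. For $p=1$, three chords produce six alternating arms in an annulus that is narrower by a bounded amount. Thus
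$$\pi_1^1(r,R)\le C(r/R)^c,\qquad\pi_3^1(r,R)\le C(r/R)^{2+c}.\tag{3.1}$$

Take $c,C$ valid both here and in Proposition 2.2. Fix $K>8$ so large that
$$C(8/K)^c\le\tfrac14,\qquad C(8/K)^{2+c}\le\tfrac1{16K^2}.\tag{3.2}$$
Let $\mathcal H(p,n)$ be the statement
$$\pi_1^p(r,Kr)\le\tfrac12\quad\text{and}\quad\pi_3^p(r,Kr)\le\tfrac1{8K^2}\quad\text{for all }r\in[1,n].$$
Define $a$ by $(2K)^a=2$, and let $M=(2K)^3$.

The statement $\mathcal H(p,n)$ implies (2.1) for $1\le r<R\le n$. Indeed, let $m=\lfloor\log_{2K}(R/r)\rfloor$ and $r_i=(2K)^ir$. The variables $N(x;r_i,Kr_i)$, $0\le i<m$, are independent, and each is at least $N(x;r,R)$. Hence $\pi_1(r,R)\le(2K)^{-am}$ and $\pi_3(r,R)\le(2K)^{-(2+a)m}$.

Let $\varepsilon_1$ be given by Proposition 2.3. We claim that there exists $n_0$ such that
$$\mathcal H(p,n)\Rightarrow\mathcal H(p,2n)\qquad\text{for all }n\ge n_0,\ p\ge1-\varepsilon_1.\tag{3.3}$$
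Otherwise there are counterexamples $(p_j,n_j)$ with $n_j\to\infty$. Proposition 2.3 gives an admissible sequence with
$$\limsup_j\ \sup_{n_j\le r\le2n_j}\pi_i^{p_j}(r,Kr)\le\limsup_j\pi_i^{p_j}(2n_j,Kn_j)\le\bar\pi_i(4,K/2).$$
By Proposition 2.2 and (3.2), $\mathcal H(p_j,2n_j)$ then holds for large $j$, a contradiction.

Finally, each event in $\mathcal H(p,n_0)$ depends on at most $C(Kn_0)^2$ sites. Its probability therefore differs from its value at $p=1$ by at most $C(Kn_0)^2(1-p)$. By (3.1) and (3.2), $\mathcal H(p,n_0)$ holds for all $p$ close enough to $1$. By (3.3), $\mathcal H(p,n)$ then holds for every $n$. This proves ii).

If the given edge contains the origin and $n>4$, then $\Delta>n$ implies $N(0;1,n/2-1)\ge1$. This proves the upper bound in i). ∎

### 3.2. The lower bound

Let $p\in[0,1]$. Set $\chi(f)=1$ for a black face $f$ and $\chi(f)=0$ for a white one. Define
$$u(f)=\chi(f)+\sum_\Lambda\operatorname{wind}(\Lambda,f),$$
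where $\Lambda$ ranges over the closed rays of diameter at most $n$. This integer depends only on the sites within distance $n+2$ of $f$.

When we cross an edge from right to left, $\chi$ decreases by $1$. If the ray of this edge is closed, its winding number increases by $1$. Therefore $u$ changes only across edges whose ray has diameter greater than $n$.

The reflection in a vertical lattice line preserves the orientation of the edges, exchanges the colours and reverses winding numbers. So if $f$ is black and $g$ is white, then $u(g)$ has the law of $1-u(f)$. Choose $f$ and $g$ at distance between $2n+10$ and $2n+20$, so that $u(f)$ and $u(g)$ are independent. With $q=\mathbb P_p[u(f)\ge1]$, we get
$$\mathbb P_p[u(f)=u(g)]\le2q(1-q)\le\tfrac12.$$
There is a dual path from $f$ to $g$ that crosses at most $Cn$ edges. Hence $Cn\,\mathbb P_p[\Delta>n]\ge1/2$. ∎

## 4. Removing the empty sites

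### 4.1. A local repair

**Lemma 4.1.** *Let $10\le s\le S-2$, and let $V$ be the set of sites within distance $s$ of $x$. Assume that all empty sites of $B(x,S+1)$ lie in $V$. Let $m$ be the number of chords of $B(x,S)$ that visit a hexagon $H_v$ with $v\in V$.*

*i) If $m\le1$, every filling of $V$ by mirrors preserves the pairing of the ends of the chords of $B(x,S)$.*

*ii) If $m=2$, exactly one of the all-black and all-white fillings preserves this pairing.*

*Proof.* The route from an end up to its first visit to a hexagon of $V$ does not depend on the filling. So a filling only determines a bijection between $m$ fixed entrances and $m$ fixed exits. This gives i).

Let $m=2$. In both constant fillings the disc contains no empty site, so the two chords are disjoint. The set $V$ is connected. In the all-black filling, both chords therefore border one connected black subset of the disc, and each lies to the right of the other. In the all-white filling, each lies to the left of the other.

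For disjoint oriented chords, this relative position is determined by their ends. Hence the two fillings give different bijections. There are only two bijections, and the original configuration realizes one of them. ∎

### 4.2. Proof of Proposition 2.3

**The construction.** Let $L\ge10^4$, to be chosen in terms of $a$ and $M$, and let $L_k=L^k$. Attach to each site an independent uniform mirror $\xi_v$. Let $\omega_1$ be the original configuration. We define $\omega_{k+1}$ from $\omega_k$ as follows, writing $N_k$ for the chord counts of $\omega_k$ and $S=L_{k+1}/10$.

An **island** is a nonempty set $I$ of empty sites of $\omega_k$, of diameter at most $10L_k$, at distance more than $3S$ from all other empty sites. Let $x_I$ be its barycentre. Distinct islands are disjoint, and so are their discs $B(x_I,S+1)$.

Call $I$ **removable** if $N_k(x_I;11L_k,S)\le2$. For each removable island, apply Lemma 4.1 with $x=x_I$ and $s=10L_k$. Use the filling $\xi$ in case i), and the unique suitable constant filling in case ii). The result is $\omega_{k+1}$.

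The construction commutes with lattice isometries and creates no empty site. The new state of a site is determined by $\omega_k$ and $\xi$ within distance $4S$. By induction,
$$\omega_k(v)\text{ is determined by }(\omega_1,\xi)\text{ within distance }L_k/2-1\text{ of }v.\tag{4.1}$$

Next, take an arc of a ray of $\omega_{k+1}$, and trim its ends until they are outside the repaired discs $B(x_I,S)$. Replace each chord of a repaired disc by the chord of $\omega_k$ with the same ends. We obtain an arc of a ray of $\omega_k$ whose ends are within $2S$ of the original ones. Non-overlapping arcs give non-overlapping arcs, and the same is true in the other direction. Summing the displacements over the levels, we get
$$N_k(x;r,R)\le N_1(x;r+L_k,R-L_k),\qquad N_1(x;r,R)\le N_k(x;r+L_k,R-L_k)\tag{4.2}$$
whenever $R-r>2L_k$.

**Few empty sites survive.** Work at parameter $p_j$, and let
$$b_k=\sup_x\mathbb P[B(x,L_k)\text{ contains an empty site of }\omega_k].$$
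Suppose that $v\in B(x,L_{k+1})$ is empty in $\omega_{k+1}$, hence also in $\omega_k$. Cover $B(x,2L_{k+1})$ by $CL^2$ discs of radius $L_k$. There are two cases.

1. Some empty site $v'$ of $\omega_k$ satisfies $5L_k<|v-v'|\le4S$. Then two covering discs, with centres more than $3L_k$ apart, contain empty sites of $\omega_k$. By (4.1), this has probability at most $CL^4b_k^2$.

2. Otherwise, the empty sites within distance $5L_k$ of $v$ form an island, which is not removable. Let $B(y,L_k)$ be a covering disc that contains $v$. Then $|x_I-y|\le6L_k$, and (4.2) gives $N_1(y;18L_k,S/2)\ge3$. By (4.1), this event is independent of $\omega_k$ in $B(y,L_k)$.

As long as $L_{k+1}\le n_j$, assumption (2.1) therefore gives
$$b_{k+1}\le CL^4b_k^2+CL^2M(360/L)^{2+a}\,b_k.$$
Choose $L$ so that the coefficient of $b_k$ in the last term is at most $1/4$. Since $b_1\le CL^2\varepsilon_1$, we can then choose $\varepsilon_1$ so that $CL^4b_1\le1/4$ and $b_1\le1/2$. By induction, $b_k\le2^{-k}$ whenever $L_k\le n_j$.

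**The admissible sequence.** Let $k=k_j$ be maximal with $L_k\le n_j/\log n_j$. Fill the remaining empty sites of $\omega_k$ according to $\xi$, and rescale by $1/n_j$. Call the resulting colouring $\sigma_j$. It satisfies (A1) with $\ell_j=L_k/n_j$, and it satisfies (A2).

For fixed $R$, a disc of radius $(R+1)n_j$ contains an empty site of $\omega_k$ with probability at most $C(R+1)^2(L\log n_j)^22^{-k}$, which tends to $0$. Outside this event, and for large $j$, (4.2) gives
$$N_{\sigma_j}(x;r,R)\le N_1(n_jx;2rn_j,Rn_j/2),\qquad N_1(n_jx;rn_j,Rn_j)\le N_{\sigma_j}(x;2r,R/2).$$
The first inequality and (2.1) give (A3) and (A4) for $R\le1$, hence for all $R$ by monotonicity. The second gives the conclusion of the proposition. ∎

## 5. Preliminary results on admissible sequences

From now on we fix an admissible sequence and drop the index $j$. The notation $o(1)$ and the words "with high probability" refer to $j\to\infty$. We set $\delta=3\ell$. Every statement also holds with the colours exchanged.

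Sides of rectangles, and the unit circle in Section 7, are tacitly moved by $o(1)$ so as to be in general position with respect to all possible interfaces.

### 5.1. Explorations

A random closed set $S$ with countably many possible values is **explorable** if each event $\{S=S_0\}$ depends only on the variables within distance $\ell$ of $S_0$. A path is **black off $S$** if its part outside $S^\delta$ is black.

The colouring outside $S_0^\delta$ is independent of $\{S=S_0\}$. Hence, for any family $\mathcal C$ of paths, which may depend on $S_0$,
$$\mathbb P[\text{some path of }\mathcal C\text{ is black off }S\mid S=S_0]\ge\mathbb P[\text{some path of }\mathcal C\text{ is black}].\tag{5.1}$$
This remains true if we also condition on variables at distance more than $\ell$ from all the paths of $\mathcal C$.

**Lemma 5.1.** *Let*
$$\theta(\mu)=\limsup_j\ \sup_x\mathbb P[\text{a black path joins }B(x,\mu)\text{ to }\partial B(x,1/3)].$$
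*Then $\theta(\mu)\to0$ as $\mu\to0$.*

*Proof.* Given $m$, use (A3) to choose radii $1/4>R_1>r_1>R_2>\dots>r_m$ with $\bar\pi_1(r_i,R_i)<1/2$. Centre these annuli at the site nearest to $x$. An annulus that no interface crosses contains a circuit of one colour. By reflection, for large $j$ each annulus contains a white circuit with probability at least $1/4$. These events are independent, so $\theta(\mu)\le(3/4)^m$ for $\mu<r_m$. ∎

### 5.2. Absence of triple points

A sequence of random colourings is **tame** if, for every $\rho>0$ and every bounded set $\Omega$,
$$\lim_{s\to0}\ \limsup_j\ \mathbb P[\exists x\in\Omega:\ N(x;s,\rho)\ge3]=0.$$
For a rectangle $P=[x_1,x_2]\times[y_1,y_2]$, let $\sigma^P$ be the colouring that equals $\sigma$ in $P$, is black on the half-strip $(-\infty,x_1]\times[y_1,y_2]$, and is white elsewhere.

**Lemma 5.2.** *Both $\sigma$ and $\sigma^P$ are tame.*

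*Proof.* For $\sigma$, cover $\Omega$ by $O(s^{-2})$ discs of radius $s$ and use (A4).

For $\sigma^P$, we may assume that $\rho$ is small compared with the sides of $P$. For $y\in\partial P$, let $T_y$ be the event that three disjoint interface arcs of $\sigma$ cross $A(y;4t,\rho/2)$ inside $P$.

The rectangle lies in a half-plane bounded by a line through $y$. Apply the half-turn about a site that is within distance $5\ell$ of $y$ and at distance at least $2\ell$ from this half-plane. The image of $T_y$ has the same probability as $T_y$ and is independent of it. Together, the two events give six crossings of $A(y;5t,\rho/3)$. So, by (A4),
$$\limsup_j\mathbb P[T_y]\le\bar\pi_3(5t,\rho/3)^{1/2}=o(t)\qquad(t\to0).$$
Take a $t$-net of $\partial P$ with $O(1/t)$ points. If $t$ is small, then with probability close to $1$ no $T_y$ occurs on this net.

On this event, count the crossings of $A(y;4t,\rho/2)$ by interfaces of $\sigma^P$.

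- At most two stay in the interior of $P$.
- At most one uses the boundary of the half-strip outside $P$.
- The others lie in $P$ and touch one of the two arcs of $\partial P$ that cross the annulus. Each of these arcs is touched by at most one of them, since a crossing that touches it separates it from the other crossings in $P$.

So there are at most five crossings, and $N_{\sigma^P}(y;4t,\rho/2)\le2$. It follows that $N_{\sigma^P}(x;s,\rho)\le2$ for all $s\le t$ and all $x$ within distance $t$ of $\partial P$.

For any other $x$, the disc $B(x,t)$ avoids $\partial P$. Outside $P$ it has at most one chord, and inside $P$ we use the tameness of $\sigma$. ∎

### 5.3. Closing small gaps

**Lemma 5.3.** *Consider a colouring with $N(x;r,R)\le2$. Let $\alpha$ be a chord of $B(x,R)$ that comes within distance $r$ of $x$. Let $\beta$ be a black path, on the black side of $\alpha$, that goes from within distance $r$ of $x$ to $\partial B(x,R)$. Then $\alpha$ and $\beta$ are joined by a black path in $B(x,R)$.*

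*Proof.* The chords cut the disc into cells, whose adjacency graph is a tree. If we remove from a cell its closed interfaces and their interiors, a connected set of one colour remains. Give the cell this colour. Adjacent cells have opposite colours.

Since $\beta$ reaches the circle, it lies in the closure of the remaining set of a black cell. Suppose that this is not the black cell bordered by $\alpha$. The path between the two cells in the tree then uses at least two chords, and it does not use $\alpha$. Each of these chords meets every segment from $\alpha$ to $\beta$. Hence $N(x;r,R)\ge3$, a contradiction. ∎

The next lemma turns the paths given by (5.1) into black paths.

**Lemma 5.4.** *Consider a tame sequence, a bounded set $\Omega$ and $\rho>0$. With high probability the following holds. Let $\Gamma$ be a finite union of disjoint compact arcs of interfaces, and let $\lambda\subset\Omega\setminus\Gamma$ be a path such that:*

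*a) $\lambda$ is black off $\Gamma$;*

*b) $\lambda$ stays at distance more than $2\rho$ from the endpoints of the arcs;*

*c) from each point of $\lambda\cap\Gamma^\delta$, the shortest segments to $\Gamma$ arrive on a black side;*

*d) each end of $\lambda$ is either in $\Gamma^\delta$ or at distance more than $2\rho$ from $\Gamma$.*

*Prolong each end that lies in $\Gamma^\delta$ by a shortest segment to $\Gamma$. Then the two ends of the prolonged path are joined by a black path in $\lambda^{2\rho}$.*

*Proof.* Let $s<\rho/10$. By tameness, if $s$ is small and then $j$ is large, with probability arbitrarily close to $1$ we have
$$N(x;4s,\rho)\le2\quad\text{and}\quad N(x;\delta,s/2)\le2\quad\text{for all }x\in\Omega.$$
Assume this. We may also assume that $\lambda$ meets $\Gamma^\delta$, since otherwise it is black.

Cut $\lambda$ into finitely many pieces of two kinds. The *long* pieces are its excursions outside $\Gamma^\delta$ of diameter more than $s$. The rest is cut into *short* pieces, of diameter at most $3s$, with both ends in $\Gamma^\delta$. For each end $z\in\Gamma^\delta$ of a piece, fix a nearest point $q(z)\in\Gamma$. By b), the chord through $q(z)$ of $B(z,\rho)$, or of $B(z,s/2)$, is contained in $\Gamma$.

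A long piece starting at such a point $z$ is black and leaves $B(z,s/2)$. By c), until it leaves, it lies on the black side of the chord through $q(z)$. Lemma 5.3 joins it to $q(z)$ within this disc.

Consider now a short piece from $z$ to $z'$. Let $\alpha,\alpha'$ be the chords of $B(z,\rho)$ through $q(z),q(z')$. Both meet $B(z,4s)$. If they are equal, this chord joins $q(z)$ to $q(z')$. Otherwise, the prolonged piece leaves $\alpha$ on its black side and reaches $\alpha'$ without meeting $\alpha$ again. So $\alpha'$ lies on the black side of $\alpha$, and Lemma 5.3 joins $q(z)$ to $q(z')$ in $B(z,\rho)$.

Concatenating these connections proves the lemma. ∎

## 6. Box-crossing estimates

Let $h(w,H)$ be the $\liminf$, as $j\to\infty$, of the infimum over all translates of $[0,w]\times[0,H]$ of the probability of a black left-right crossing. By reflection, white crossings give the same quantity.

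**Lemma 6.1.** *For every $t\ge1$, $h(t,1)$ is bounded below by a positive constant that depends only on $t$.*

*Proof.* Consider a lattice rhombus with two vertical sides. The reflection in its short diagonal exchanges the colours and the two pairs of opposite sides. By planar duality, its vertical sides are joined by a black path with probability at least $1/2$. Its height is $\sqrt3$ times its width, so $h(1,2)\ge1/2$. We will show that
$$h(4w/3,H+2)\ge h(w,H)^2/4\qquad(w\ge1,\ H\ge2).\tag{6.1}$$
Iterating (6.1) gives arbitrarily large aspect ratios. Applying the result to dilations of the sequence then proves the lemma.

Write $h=h(w,H)$ and $P=[-w,w]\times[0,H+1]$. We take the origin to be a site, and denote by a bar the reflection in the vertical axis. Let $T$ be the union of the right side of $P$ and the right half of its bottom side. Let $F$ be the event that a black path in $P$ joins the left side to $T$.

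In $\sigma^P$, the two horizontal sides of the half-strip belong to one bi-infinite interface $\mathcal I$. Below, $\mu>0$ is small, and Lemma 5.4 is applied to $\sigma^P$ with $\rho=\mu/3$.

*Step 1: $\liminf\mathbb P[F]\ge h/2$.* Follow $\mathcal I$ from $(-w-1,H+1)$ towards $P$, until it first hits $\{x=-2\delta\}$ or $\{y=1/2\}$. This gives an explorable arc $\gamma$ with tip $z$. Let $E$ be the event that it stops on the first line. A black crossing of $[-w,0]\times[1,H+1]$ forces $E$, so $\mathbb P[E]\ge h-o(1)$.

On $E$, the curve $\gamma\cup[z,\bar z]\cup\bar\gamma$ cuts $[-w-1,w+1]\times[0,H+2]$ in two. Let $Q$ be the lower part, which lies on the black side of $\gamma$. Let $\alpha$ consist of $\gamma$ and the left half of $[z,\bar z]$. Let $\beta$ be the part of $\partial Q$ on the right side of the large rectangle and on the right half of its bottom side.

The arcs $\alpha,\bar\alpha,\beta,\bar\beta$ make up $\partial Q$, in this cyclic order. For any colouring of $Q$, a black path joins $\beta$ to $\alpha$ or a white path joins $\bar\beta$ to $\bar\alpha$. For a fixed $Q$ these two events have the same probability, which is therefore at least $1/2$. Discarding the paths that meet $B(z,\mu)$ costs at most $\theta(\mu)+o(1)$.

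By (5.1), given $\gamma$, with probability at least $1/2-\theta(\mu)-o(1)$ there is a path in the closure of $Q$ from $\beta$ to $\gamma$ that is black off $\gamma$ and avoids $B(z,\mu)$. Stop it when it first meets $\gamma^\delta$ or the left side of $P$, and keep the part after its last visit to $T$. This part lies in $P$.

If it does not meet $\gamma^\delta$, it realizes $F$. Otherwise, its last point is its only point in $\gamma^\delta$. A shortest segment from this point to $\gamma$ stays in $\{x<0\}$ and away from $z$, hence in $Q$. So Lemma 5.4 joins $T$ to $\gamma$ by a black path of $\sigma^P$. Continuing along $\gamma$ we reach the half-strip, so $F$ holds. Letting $\mu\to0$ completes Step 1.

Now apply Step 1 with the colours exchanged, and reflect. We find that a black path in $P$ joins the right side to $\bar T$ with probability at least $h/2-o(1)$.

*Step 2: gluing.* Follow $\mathcal I$ from $(-w-1,0)$ towards $P$, until it first hits the line $\{x=w/2\}$ or the right half of the bottom side. The event $F$ forces such a hit. Call the explored arc $\gamma'$ and its tip $z'$.

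If $z'$ is on the line, then $\gamma'$ contains a black crossing of $P'=[-w,w/2]\times[0,H+1]$.

Otherwise, extend $\gamma'$ by a half-line going left from its start and a half-line going down from $z'$. The resulting curve separates the plane, and the right side of $P$ is on its black side. Every path in $P$ from the right side to $\bar T$ meets $\gamma'$ or the left side. By (5.1), given $\gamma'$, with probability at least $h/2-\theta(\mu)-o(1)$ some such path is black off $\gamma'$ and avoids $B(z',\mu)$.

Stop this path when it first meets $(\gamma')^\delta$ or the left side. In the first case, a shortest segment to $\gamma'$ stays in $P$ and away from $z'$, so it arrives on the black side and Lemma 5.4 applies. In both cases we obtain a black crossing of $P$.

Letting $\mu\to0$, we see that $P'$ is crossed with probability at least $h^2/4-o(1)$. Invariance under lattice translations gives (6.1). ∎

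By dilation and rotation, Lemma 6.1 applies to rectangles of any fixed size whose long sides are perpendicular to a lattice direction.

**Lemma 6.2.** *There is an absolute constant $c_0>0$ such that, for each $r>0$, all large $j$ and all $x$, the annulus $A(x;r,20r)$ contains a black circuit around $x$ with probability at least $c_0$.*

*Proof.* Let $\gamma^+$ be the highest interface arc that crosses $[-12,12]\times[1,4]$ from left to right with black below it. It exists if the bottom third of this rectangle has a black crossing and the top third has a white crossing. By Lemma 6.1 and independence, it exists with probability at least $c$. The closed part $S^+$ of the rectangle above $\gamma^+$ is explorable.

Define $\gamma^-$ and $S^-$ in the same way in $[-12,12]\times[-4,-1]$, using the lowest arc with black above it. They are independent of $\gamma^+$.

Take two horizontal $14\times1$ rectangles, rotate them by $2\pi/3$, and centre them at $(\pm7,0)$. Their lengthwise crossings go from $\{y>5\}$ to $\{y<-5\}$ within $\{3\le|x|\le11\}$. By (5.1), with conditional probability at least $c$, both rectangles have a crossing that is black off $S^+\cup S^-$.

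On each crossing, take the part between its last visit to $(S^+)^\delta$ and its next visit to $(S^-)^\delta$. It satisfies the assumptions of Lemma 5.4 with $\Gamma=\gamma^+\cup\gamma^-$ and $\rho=1/10$. We obtain two black paths from $\gamma^+$ to $\gamma^-$, one on each side of the origin. Together with $\gamma^\pm$, they contain a black circuit around the origin in $\{1\le|z|\le13\}$. Dilations and lattice translations give the statement. ∎

Using independent concentric annuli, we deduce that
$$\limsup_j\ \sup_x\mathbb P[A(x;r,R)\text{ contains no black circuit around }x]\le C(r/R)^c.\tag{6.2}$$
No interface can cross a black circuit. **This proves the first estimate of Proposition 2.2.**

**Lemma 6.3.** *For every $m\ge1$, we have $\limsup_j\mathbb P[N(0;1/2,1)>m]\le Ce^{-cm}$.*

*Proof.* Let $Z$ be the number of interface arcs that cross $[0,10]\times[0,1]$ from bottom to top. On $\{Z\ge i\}$, let $\gamma$ be the $i$-th one from the left. The closed part $S$ of the rectangle to the left of $\gamma$ is explorable. Suppose for instance that the right side of $\gamma$ is black.

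By (5.1), with conditional probability at least $c$, some horizontal crossing of $[0,11]\times[1/3,2/3]$ is black off $S$. Follow it from the right until it meets $S^\delta$. Lemma 5.4, with $\Gamma=\gamma$ and $\rho=1/10$, gives a black path from $\gamma$ to $\{x=11\}$ inside $\{0<y<1\}$. This forces $Z=i$. Thus
$$\mathbb P[Z\ge i+1]\le(1-c)\,\mathbb P[Z\ge i]+o(1).$$

A crossing of $A(0;1/2,1)$ has a projection of length more than $2/5$ on some lattice direction. So it crosses, in the short direction, one of a bounded number of fixed $2\times\frac15$ rectangles whose long sides are perpendicular to a lattice direction. The estimate above applies to each of them, and a union bound concludes. ∎

## 7. The three-chord estimate

We now prove the second estimate of Proposition 2.2. Fix a small $r>0$ and let $W=B(0,1)$. In this section, chords are chords of $W$.

Let $\mathcal D$ be the family of open discs of radius $r$ centred at the points of $100r\mathbb Z^2\cap B(0,1/8)$. For $D\in\mathcal D$ with centre $x$, set
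$$A_D=A(x;2r,40r),\qquad A'_D=A(x;2r,1/4).$$
All these annuli lie in $B(0,3/8)$, and the annuli $A_D$ are at distance at least $20r$ from each other.

Let $Y$ be the number of discs of $\mathcal D$ that meet at least three chords. We will prove that
$$\limsup_j\mathbb E[Y]\le Cr^c.\tag{7.1}$$
Let $\mathcal G$ be the event of Lemma 5.4 for $\sigma$, for both colours, with $\Omega=W$ and $\rho=r/10$. It holds with high probability.

### 7.1. Reduction to two chords

Let $\mathcal F$ be generated by the variables within distance $\ell$ of $A(0;1/2,1)$. It determines $N=N(0;1/2,1)$, and the $2N$ ends of the chords counted by $N$.

We say that a chord **shows** black to another chord if the latter lies on its black side, and similarly for white. Consider an ordered pair $(u,v)$ of the $2N$ ends. Let $\gamma$ and $\eta$ be the chords that start from $u$ and $v$. When $\gamma\ne\eta$, we distinguish two types.

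**Type I:** $\gamma$ shows black to $\eta$, and $\eta$ shows white to $\gamma$. Let $Y_{uv}$ be the number of discs of $\mathcal D$ that meet both chords.

**Type II:** the two chords show the same colour to each other. Let $U$ be the component of $W\setminus(\gamma\cup\eta)$ between them. Its boundary contains two arcs of $\partial W$. Let $J$ be the one that has $v$ as an endpoint. A **bottleneck** of $D$ is a component of $D\cap U$ that contains the interior of a path in $D$ from $\gamma$ to $\eta$. Let $Y_{uv}$ be the number of discs that have a bottleneck met by a third chord starting from $J$.

In all other cases, set $Y_{uv}=0$. We claim that
$$Y\le\sum_{u,v}Y_{uv}.\tag{7.2}$$

Indeed, suppose that three chords meet $D$. Take a polygonal path in $D$ that meets all three, and then a minimal subpath with this property. Its ends lie on two different chords $\gamma,\eta$. Its interior avoids these two chords and meets the third.

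If $\gamma$ and $\eta$ show different colours to each other, then $D$ is counted in type I, for one of the two orders. Otherwise, the interior of the subpath lies in a bottleneck. The third chord meets this bottleneck and starts from one of the two arcs of $\partial U\cap\partial W$. So $D$ is counted in type II for a suitable end $v$ of $\eta$. This proves (7.2).

**Lemma 7.1.** *For large $j$, every pair $(u,v)$ and every $m\ge1$,*
$$\mathbb P[Y_{uv}\ge m,\ \mathcal G\mid\mathcal F]\le2\min\{(1-c_0)^m,\ Cr^c\}.$$

We bound the contribution of each type by the minimum.

### 7.2. Proof of Lemma 7.1 for type I

Explore $\gamma$. If $v$ lies on its black side, explore $\eta$ from $v$. Let $D_1,D_2,\dots$ be the discs that meet $\gamma$ and whose closure is reached by $\eta$, in the order in which they are reached. Let $\eta_i$ be $\eta$ stopped when it reaches the closure of $D_i$, and let $\Gamma_i=\gamma\cup\eta_i$.

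**Claim.** *On $\mathcal G$, if the pair is of type I, then no circuit around $D_i$ in $A'_{D_i}$ is black off $\Gamma_i$.*

To prove this, join the tip of $\eta_i$ to $\gamma$ by a segment $s$ through $D_i$, stopped at its first point on $\gamma$. The curve $\eta_i\cup s$ cuts the black side of $\gamma$ in two. Let $Q$ be the part on the black side of $\eta_i$. Its boundary consists, in cyclic order, of $\eta_i$, $s$, an arc of $\gamma$ and an arc of $\partial W$.

A circuit as in the claim separates $s$ from $\partial W$. So it contains an arc that crosses $Q$ from $\eta_i$ to $\gamma$. This arc is at distance at least $r$ from $s$ and from $\partial W$. Segments of length at most $\delta$ from it to $\Gamma_i$ therefore stay in $Q$ until they hit $\Gamma_i$, and they arrive on a black side.

After trimming the two ends of the arc slightly, we can apply Lemma 5.4. It gives a black path in $W$ from $\eta$ to $\gamma$. This is impossible, because $\gamma$ lies on the white side of $\eta$. The claim follows.

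Let $X_i$ be the event that $D_i$ exists and that some circuit around it in $A_{D_i}$ is black off $\Gamma_i$. Condition on $\mathcal F$, on $\Gamma_i$ and on the outcomes of $X_1,\dots,X_{i-1}$. This involves only variables within distance $\ell$ of $\Gamma_i$, of $A(0;1/2,1)$ and of the earlier annuli. By (5.1) and Lemma 6.2, $X_i$ has conditional probability at least $c_0$.

On $\mathcal G$, a pair of type I with $Y_{uv}\ge m$ requires that $D_1,\dots,D_m$ exist and that $X_1,\dots,X_m$ all fail. This has probability at most $(1-c_0)^m$. Using the claim only for $A'_{D_1}$, together with (5.1) and (6.2), gives the bound $Cr^c$. ∎

### 7.3. Proof of Lemma 7.1 for type II

Condition on $\mathcal F$ and on the explorable set $\Gamma=\gamma\cup\eta$. Suppose for instance that the two chords show black to each other.

The bottlenecks are disjoint connected subsets of $U$, each of which separates $J$ from the opposite arc. They are therefore totally ordered, starting from $J$, and a path in $U$ from $J$ to one of them meets all the earlier ones. List the discs that have a bottleneck as $D_1,D_2,\dots$, in the order of their first bottlenecks. If $Y_{uv}\ge m$, then some chord starting from $J$ meets a bottleneck of each of $D_1,\dots,D_m$.

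**Claim.** *On $\mathcal G$, if some circuit around $D$ in $A'_D$ is black off $\Gamma$, then no chord starting from $J$ meets a bottleneck of $D$.*

Let $V$ be a bottleneck of $D$, and let $s\subset D$ be a simple path from $\gamma$ to $\eta$ through $V$. Let $Q$ be the part of $U$ between $J$ and $s$. The circuit separates $s$ from $J$, so it contains an arc that crosses $Q$ from $\gamma$ to $\eta$.

As in type I, Lemma 5.4 gives a black path from $\gamma$ to $\eta$ within distance $r/5$ of this arc. This path starts on $\partial Q$, avoids $D$ and $\partial W$, and cannot cross $\gamma$ or $\eta$. So it stays in the closure of $Q$ and separates $V$ from $J$. Along the white side of a chord from $J$ to $V$, there would be a path in the interior of the white set that meets this black path. This is impossible, and the claim follows.

Given $\mathcal F$ and $\Gamma$, the list of discs is fixed. The events that $A_{D_i}$ contains a circuit around $D_i$ that is black off $\Gamma$ are independent, and each has probability at least $c_0$. This gives the bound $(1-c_0)^m$. Using $A'_{D_1}$ gives the bound $Cr^c$. ∎

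### 7.4. End of the proof of Proposition 2.2

Summing Lemma 7.1 over $m$ gives
$$\mathbb E[Y_{uv}\mathbf 1_{\mathcal G}\mid\mathcal F]\le Cr^c\log(1/r).$$
Let $m_0=\lceil\log^2(1/r)\rceil$. Since $Y\le Cr^{-2}$, (7.2) yields
$$\mathbb E[Y]\le Cm_0^2\,r^c\log(1/r)+Cr^{-2}\big(\mathbb P[N>m_0]+1-\mathbb P[\mathcal G]\big).$$
Let $j\to\infty$ and apply Lemma 6.3. This proves (7.1), after decreasing $c$.

Finally, let $x$ be any point and let $D\in\mathcal D$. For large $j$, a lattice translation brings $x$ within distance $r/4$ of the centre of $D$. The translate of the event $\{N(x;r/2,2)\ge3\}$ then implies that three chords of $W$ meet $D$. Since $|\mathcal D|\ge cr^{-2}$, we conclude from (7.1) that
$$\bar\pi_3(r/2,2)\le Cr^{2+c}.$$
All the constants are absolute, so the same bound holds for every dilation of the sequence. This is the second estimate of Proposition 2.2 for small ratios of radii, and the other ratios are covered by increasing $C$. The proof of Theorem 1.2 is complete. ∎

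## References

[BG17] V. Beffara and D. Gayet. Percolation without FKG. arXiv:1710.10644.

[BT92] L. A. Bunimovich and S. E. Troubetzkoy. Recurrence properties of Lorentz lattice gas cellular automata. *J. Stat. Phys.* 67, 1992.

[CC96] M.-S. Cao and E. G. D. Cohen. Scaling of particle trajectories on a lattice I: critical behavior. arXiv:cond-mat/9608159.

[CN06] F. Camia and C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268, 2006.

[CW95] E. G. D. Cohen and F. Wang. New results for diffusion in Lorentz lattice gas cellular automata. *J. Stat. Phys.* 81, 1995. arXiv:comp-gas/9501003.

[DRS12] B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. *J. Comput. System Sci.* 78, 2012.

[EGH25] D. Elboim, A. Gloria and F. Hernández. Diffusivity of the Lorentz mirror walk in high dimensions. arXiv:2505.01341.

[Gác86] P. Gács. Reliable computation with cellular automata. *J. Comput. System Sci.* 32, 1986.

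[Gri99] G. Grimmett. *Percolation*, 2nd edition. Springer, 1999.

[JRS03] J. L. Jacobsen, N. Read and H. Saleur. Dense loops, supersymmetry, and Goldstone phases in two dimensions. *Phys. Rev. Lett.* 90, 2003.

[KC91] X. P. Kong and E. G. D. Cohen. Diffusion and propagation in triangular Lorentz lattice gas cellular automata. *J. Stat. Phys.* 62, 1991.

[KeS17] A. Kemppainen and S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45, 2017.

[KoS13] G. Kozma and V. Sidoravicius. Lower bound for the escape probability in the Lorentz mirror model on $\mathbb Z^2$. arXiv:1311.7437.

[KSZ98] H. Kesten, V. Sidoravicius and Y. Zhang. Almost all words are seen in critical site percolation on the triangular lattice. *Electron. J. Probab.* 3, 1998.

[Li21] L. Li. On the Manhattan pinball problem. *Electron. Commun. Probab.* 26, 2021.

[Nol08] P. Nolin. Near-critical percolation in two dimensions. *Electron. J. Probab.* 13, 2008.

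[NSSO13] A. Nahum, P. Serna, A. M. Somoza and M. Ortuño. Loop models with crossings. arXiv:1303.2342.

[Rya26] K. Ryan. The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2. arXiv:2608.21306.

[Van18] H. Vanneuville. Annealed scaling relations for Voronoi percolation. arXiv:1806.08452.

[Wer09] W. Werner. Lectures on two-dimensional critical percolation. In *Statistical Mechanics*, IAS/Park City Math. Ser. 16, 2009.
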